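\documentclass[12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\interior}{int}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Collapsed convex ancient solutions]{Collapsed convex ancient solutions to flows by norms of the second fundamental form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify, in every dimension and without symmetry assumptions, the convex ancient solutions in slabs to the flow by $|A|$, or by any $\ell^p$ norm of the principal curvatures with $1<p<\infty$. They correspond to the lower semicontinuous functions on a sphere. For a large class of inverse-concave speeds, this classification holds if and only if the speed satisfies a Dini condition.
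\end{abstract}

\maketitle

\section{Introduction}

A family $\{\Omega_t\}$ of smoothly bounded open convex sets in $\R^{n+1}$, $n\ge 2$, \emph{evolves with speed $f$} if the boundaries admit parametrizations $X(\cdot,t)$ with
\begin{equation}\label{eq:flow}
\partial_tX=-f(\kappa_1,\dots,\kappa_n)\,\nu\,,
\end{equation}
where $\nu$ is the outward unit normal and the $\kappa_i$ are the principal curvatures. We call $f:[0,\infty)^n\to\R$ \emph{admissible} if it is continuous, symmetric and homogeneous of degree one, if it is smooth with positive partial derivatives on $(0,\infty)^n$, if $f(1,0,\dots,0)=1$, and if it is \emph{inverse-concave}, meaning that $f_*(r):=1/f(r_1^{-1},\dots,r_n^{-1})$ is concave. Our main examples are the norms
\[
|A|_p:=(\kappa_1^p+\dots+\kappa_n^p)^{1/p}\,,\qquad 1<p<\infty\,.
\]

These flows degenerate where a principal curvature vanishes. We therefore work with generalized solutions, defined by smooth approximation from the inside (Definition \ref{def:solution}). Every smooth convex solution, compact or not, is a generalized one. A solution is \emph{ancient} if it is defined for all sufficiently negative times, and the region it \emph{sweeps out} is $\cup_t\Omega_t$.

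Write points of $\R^{n+1}$ as $x=(y,z)\in\R^n\times\R$. For every admissible speed and every $e\in S^{n-1}$, the slab $\Pi:=\{|z|<\pi/2\}$ is swept out by each of the following convex ancient solutions.
\begin{itemize}
\item[--] The \emph{stationary slab} $\Omega_t\equiv\Pi$.
\item[--] The \emph{Grim hyperplane} $\mathrm{G}^e_t:=\{x\in\Pi:\cos z>\mathrm{e}^{t+y\cdot e}\}$.
\item[--] The \emph{Angenent cylinder} $\mathrm{A}^e_t:=\{x\in\Pi:\cos z>\mathrm{e}^{t}\cosh(y\cdot e)\}$.
\end{itemize}

We will find all the others. After a rigid motion and a parabolic rescaling, a solution which lies in some slab lies in $\Pi$ and in no slab properly contained in $\Pi$. If it is also convex, ancient and not stationary, we call it a \emph{slab solution}. Its \emph{arrival time} is $u(x):=\sup\{t:x\in\Omega_t\}$ and its \emph{asymptotic displacement} is
\begin{equation}\label{eq:g}
g(e):=\lim_{t\to-\infty}\Big(t+\sup_{(y,z)\in\Omega_t}y\cdot e\Big)\in(-\infty,\infty]\,,\qquad e\in S^{n-1}.
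\end{equation}
We shall see that the limit always exists. Put $g^*(y):=\sup_{e\in S^{n-1}}(y\cdot e-g(e))$.

\begin{theorem}\label{thm:main}
Let $f=|A|_p$ with $1<p<\infty$ or, more generally, let $f$ be an admissible speed such that
\begin{equation}\label{eq:Dini}
\int_0^1\frac{\omega(s)}{s^2}\,ds<\infty\,,\quad\text{where}\quad\omega(s):=f(1,s,\dots,s)-1\,.
\end{equation}
Then the asymptotic displacement is a bijection from the set of slab solutions onto the set of lower semicontinuous functions $g:S^{n-1}\to(-\infty,\infty]$ with $g\not\equiv\infty$. Two slab solutions satisfy $u\le\tilde u$ if and only if $g\le\tilde g$. Moreover, there is a constant $C=C(f)$ such that
\begin{equation}\label{eq:formula}
\log\cos z-g^*(y)-C\le u(y,z)\le\log\cos z-g^*(y)\quad\text{in }\Pi\,.
\end{equation}
\end{theorem}

Condition \eqref{eq:Dini} is sharp: when it fails, as it does for the mean curvature, no bounded function is an asymptotic displacement (Theorem \ref{thm:sharp}). When it holds, the geometry of a solution can be read off from $g$.

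\begin{corollary}\label{cor:main}
Let $f$ be as in Theorem \ref{thm:main}, let $\{\Omega_t\}$ be a slab solution and set $D:=\{g<\infty\}$.
\begin{itemize}
\item[(a)] The solution is symmetric under $z\mapsto-z$. It is invariant under an element of $O(n)$ if and only if $g$ is.
\item[(b)] As $t\to-\infty$, the sets $|t|^{-1}\Omega_t$ converge to $\{(y,0):y\cdot e\le1\text{ for all }e\in D\}$.
\item[(c)] The sets $\Omega_t$ are bounded if and only if $D$ lies in no closed hemisphere. They are nonempty for all $t\in\R$ if $\overline D$ lies in an open hemisphere.
\item[(d)] The solution translates with velocity $(V,0)$ if and only if $V\cdot e=-1$ for all $e\in D$.
\end{itemize}
\end{corollary}

Thus there is exactly one $O(n)$-invariant slab solution up to time translation, but there is an infinite dimensional family of bounded ones for which the limit in (b) is the unit disc. The translators of a given velocity $V$ with $|V|>1$ correspond to the lower semicontinuous functions on an $(n-2)$-sphere. If $D$ consists of three nearby points of a great circle, we obtain an eternal solution which does not translate.

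For curve shortening flow, the convex ancient solutions were classified by Daskalopoulos, Hamilton and \v Se\v sum \cite{DHS}, X.-J.~Wang \cite{Wa} and Bourni, Langford and Tinaglia \cite{BLTcsf}. For mean curvature flow, Wang proved that a nonflat convex ancient solution sweeps out either the whole space or a slab. The solutions of the first kind are the noncollapsed ones \cite{BLL}, and they have been classified; see \cite{ADS,BC,BaLa}. In slabs, Bourni, Langford and Tinaglia constructed the rotationally symmetric `ancient pancake' and proved that it is unique in its symmetry class \cite{BLTpancake}. They later constructed solutions emerging from circumscribed polytopes, including eternal ones which do not translate, and proved reflection symmetry when $n=2$ \cite{BLTpoly}. Translators in slabs were studied in \cite{Wa,BLTtrans,HIMW}.

For fully nonlinear speeds, Langford and Rengaswami \cite{LR} constructed ancient pancakes for a large class of flows and proved their uniqueness among $O(n)$-invariant solutions. Sheng and Zhu \cite{SZ} have recently extended Wang's dichotomy. Their theorem shows that a smooth, strictly convex ancient solution to the flow by $|A|_p$ either sweeps out the whole space and is interior noncollapsed, or sweeps out a slab and is collapsed. Theorem \ref{thm:main} describes the second alternative, for which we know of no earlier classification without rotational symmetry. We do not treat the noncollapsed solutions. We also do not determine which $g$ give smooth solutions, although the boundaries are always locally of class $C^{1,1}$ (Lemma \ref{lem:C11}).

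The only substantial outside result we use is that smooth convex bodies contract to round points. In Section \ref{sec:arrival}, we set up the flow of convex sets and record its behaviour under Minkowski addition. In Section \ref{sec:displacement}, we show that a slab solution has the profile of a Grim hyperplane of full width in each direction in which $g$ is finite. In Section \ref{sec:barriers}, we construct inner barriers and prove \eqref{eq:formula}. In Section \ref{sec:classification}, we prove uniqueness by taking the Minkowski combination of a solution with a barrier and letting the flow repeatedly halve the weight of the barrier. This is a version of Krasnosel'ski\u{\i}'s argument for concave monotone operators \cite{Kr}. Envelopes of translates of one radial barrier were used by Treibergs \cite{Tr} for spacelike hypersurfaces in Minkowski space. In that setting, a classification by lower semicontinuous functions was obtained by Bonsante, Seppi and Smillie \cite{BSS}.

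\section{The arrival time}\label{sec:arrival}

In this section and the next, $f$ is any admissible speed. For a quadratic form $M$ on an $n$-dimensional Euclidean space, let $f(M)$ be the value of $f$ at the positive parts of the eigenvalues of $M$. This is continuous and nondecreasing in $M$, and it is at least the largest eigenvalue of $M$. For a $C^2$ function $\Phi$ on an open subset of $\R^{n+1}$, define
\[
Q[\Phi](x):=\max\big\{f\big(-D^2\Phi(x)|_E\big):E\subset\ker D\Phi(x),\ \dim E=n\big\}\,.
\]
The function $Q[\Phi]$ is upper semicontinuous.

Let $\K$ be the class of compact convex bodies with smooth boundary and positive principal curvatures. Since $f\ge\max_i\kappa_i$, the concave function $f_*$ vanishes on the boundary of the positive cone. So the following theorem of Andrews, McCoy and Zheng applies. For convex speeds such as $|A|_p$, it is due to Andrews.

\begin{theorem}[\cite{An,AMZ}]\label{thm:round}
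For each $K\in\K$ there is a unique smooth solution $\{K_t\}_{t\in[0,T)}\subset\K$ to \eqref{eq:flow} with $K_0=K$ which contracts to a point $x_0$ as $t\to T<\infty$. The bodies $(2f(1,\dots,1)(T-t))^{-1/2}(K_t-x_0)$ converge to the unit ball.
\end{theorem}

Denote by $v_K:K\to[0,T]$ the arrival time of this solution, so that $K_t=\{v_K\ge t\}$.

\begin{lemma}\label{lem:touch}
Let $\Phi$ be $C^2$ near $x\in\interior K$. If $v_K-\Phi$ has a local minimum at $x$, then $Q[\Phi](x)\ge1$. If it has a local maximum at $x$, then $Q[\Phi](x)\le1$.
\end{lemma}
\begin{proof}
Away from $x_0$, the level sets of $v_K$ have speed $|Dv_K|^{-1}$ and second fundamental form $-|Dv_K|^{-1}D^2v_K$, so $Q[v_K]=1$. At $x_0$, Theorem \ref{thm:round} gives
\[
v_K(x)=T-\frac{|x-x_0|^2}{2f(1,\dots,1)}+o(|x-x_0|^2)\,,
\]
and the quadratic on the right also has $Q=1$. In either case the lemma follows from the monotonicity of $f$.
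\end{proof}

Inverse-concavity enters our arguments through the next lemma. Its second assertion is a known form of the differential Harnack inequality \cite{AnHarnack,BL}.

\begin{lemma}\label{lem:Minkowski}
If $K,K'\in\K$ and $\theta\in[0,1]$, then
\[
(1-\theta)K_t+\theta K'_t\subset\big((1-\theta)K+\theta K'\big)_t
\]
for as long as $K_t$ and $K'_t$ both exist. Moreover, $\sqrt{v_K}$ is concave.
\end{lemma}
\begin{proof}
The support function of a solution satisfies $\partial_th=-G(\nabla^2h+hI)$ on $S^n$, where $G=1/f_*$. A symmetric concave function of the eigenvalues is a concave function of the matrix \cite{Da}, so $G$ is convex and decreasing on positive definite matrices. A convex combination of two solutions therefore satisfies $\partial_th\le-G(\nabla^2h+hI)$, and the inclusion follows from the maximum principle. In particular, the right hand side cannot be the first to contract to a point.

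Now let $\tau_0,\tau_1\in(0,T)$ and $\alpha_0,\alpha_1>0$ with $\alpha_0+\alpha_1=1$. Put $\sqrt\tau:=\sum\alpha_i\sqrt{\tau_i}$, $a_i:=\sqrt{\tau/\tau_i}$ and $\theta_i:=\alpha_i/a_i$. Then $\sum\theta_i=1$, $K=\sum\theta_i(a_iK)$ and, by scaling, $(a_iK)_\tau=a_iK_{\tau_i}$. Hence $\sum\alpha_iK_{\tau_i}\subset K_\tau$, which is the second assertion.
\end{proof}

For an open convex set $\Omega\subset\R^{n+1}$ and $\tau\ge0$, define
\[
S_\tau\Omega:=\bigcup_{K\in\K,\ K\subset\Omega}\{v_K>\tau\}\,.
\]
Each compact subset of $\Omega$ lies in the interior of one of these bodies $K$. By the avoidance principle, the union is directed, so $S_\tau\Omega$ is open and convex, and each of its compact subsets lies in a single set $\{v_K>\tau\}$. Also $K_\tau\subset S_\tau\Omega$ whenever $K\subset\Omega$. These remarks and Lemma \ref{lem:Minkowski} show that $S_\tau$ preserves inclusions, commutes with isometries and increasing unions, and satisfies
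\begin{gather}
S_\sigma S_\tau=S_{\sigma+\tau}\,,\qquad S_\tau\Omega=\bigcup_{\sigma>\tau}S_\sigma\Omega\,,\qquad S_{\lambda^2\tau}(\lambda\Omega)=\lambda S_\tau\Omega\,,\label{eq:semigroup}\\
(1-\theta)S_\tau\Omega+\theta S_\tau\Omega'\subset S_\tau\big((1-\theta)\Omega+\theta\Omega'\big)\,.\label{eq:Minkowski}
\end{gather}

\begin{definition}\label{def:solution}
A \emph{convex ancient solution} is a family $\{\Omega_t\}_{t\in\R}$ of open convex sets, not all empty, such that $\Omega_{t+\tau}=S_\tau\Omega_t$ for all $t\in\R$ and $\tau\ge0$.
\end{definition}

We shall use the following comparison principle.

\begin{lemma}\label{lem:inner}
Let $O\subset\R^{n+1}$ be open, let $J\ni0$ be an open interval and let $\rho\in C^2(O\times J)$ satisfy $\partial_t\rho<0$. Suppose that $Z:=\{(x,t):t\ge0,\ \rho(x,t)\ge0\}$ is compact and that $Q[\rho(\cdot,t)]<-\partial_t\rho$ on $Z$. If the slice $Z_0$ lies in an open convex set $\Omega$, then $Z_\tau\subset S_\tau\Omega$ for all $\tau\ge0$.
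\end{lemma}
\begin{proof}
The equation $\rho(x,\beta(x))=0$ defines a $C^2$ function $\beta$ near $Z_0$, and $Z_\tau=\{x\in Z_0:\beta(x)\ge\tau\}$. On $\ker D\beta=\ker D\rho$ we have $D^2\rho+\partial_t\rho\,D^2\beta=0$. So $Q[\beta]<1$ on $Z_0$. Choose $K\in\K$ with $Z_0\subset\interior K$ and $K\subset\Omega$. If the minimum of $v_K-\beta$ over $Z_0$ were nonpositive, it would occur where $\beta\ge v_K>0$, hence in the interior of $Z_0$. This contradicts Lemma \ref{lem:touch}. So $v_K>\beta$ on $Z_0$.
\end{proof}

It follows that Definition \ref{def:solution} includes all smooth solutions. Smoothness is understood to include that the spacetime track of the boundaries is properly embedded. No curvature bound is needed.

\begin{lemma}\label{lem:smooth}
If $\{\Omega_t\}_{t\in J}$ is a smooth convex solution to \eqref{eq:flow} on an open interval $J$, then $\Omega_{t+\tau}=S_\tau\Omega_t$ whenever $t<t+\tau$ both lie in $J$.
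\end{lemma}
\begin{proof}
We may take $t=0$. The avoidance principle, applied with a compact inner solution, gives $S_\tau\Omega_0\subset\Omega_\tau$. For the converse, consider a point of $\Omega_\tau$, which we take to be the origin. Choose $\tau<\tau_1<\tau_2$ in $J$ with $0\in\Omega_{\tau_1}$ and put $\lambda:=\sqrt{\tau_1/\tau}>1$. Then $\lambda\Omega_0$ contains the $c$-neighbourhood of $\Omega_0$ for some $c\in(0,1)$.

Let $d(x,t):=\dist(x,\Omega_t)$. The function $P:=d^3$ is $C^2$. Where $d>0$, we have $\partial_td=f(\kappa)$, and $D^2d$ has eigenvalues $0$ and $\kappa_i/(1+d\kappa_i)$, with $\kappa$ evaluated at the nearest boundary point. Hence $0\le D^2P\le6d\,I$ and $Q[-P]\le\partial_tP$ everywhere. For $t<\tau_2$, set
\[
\rho:=c^3-P-\eps\sqrt{1+|x|^2}-\frac{\delta}{\tau_2-t}\,,\qquad\delta:=\tfrac12c^3(\tau_2-\tau_1)\,.
\]
Where $d\le\eps^{1/4}$, we have $D^2\rho=O(\eps^{1/4})$. Where $\eps^{1/4}\le d\le1$, we have $|DP|\ge3\sqrt\eps$, so the angle between $\ker D\rho$ and $\ker DP$ is $O(\sqrt\eps)$. By the continuity of $f$, it follows that $Q[\rho]\le\partial_tP+o(1)$ as $\eps\to0$, uniformly on $\{d\le1\}$. Since $-\partial_t\rho\ge\partial_tP+\delta\tau_2^{-2}$ for $t\ge0$, Lemma \ref{lem:inner} applies when $\eps$ is small. Now $Z_0\subset\lambda\Omega_0$ and $0\in Z_{\tau_1}$, so $0\in S_{\tau_1}(\lambda\Omega_0)=\lambda S_\tau\Omega_0$.
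\end{proof}

Consider now a convex ancient solution, with arrival time $u$ defined on $\U:=\cup_t\Omega_t$. By \eqref{eq:semigroup}, $\Omega_t=\{u>t\}$ and, for each $t_0$,
\begin{equation}\label{eq:sup}
u=t_0+\sup\{v_K:K\in\K,\ K\subset\Omega_{t_0}\}\quad\text{on }\Omega_{t_0}\,.
\end{equation}

\begin{lemma}\label{lem:concave}
If the solution is not stationary, then $u$ is finite and concave on $\U$. If, in addition, $\Phi$ is $C^2$ and $u-\Phi$ has a local minimum at $x\in\U$, then $Q[\Phi](x)\ge1$.
\end{lemma}
\begin{proof}
The supremum in \eqref{eq:sup} is directed, so $\sqrt{u-t_0}:\Omega_{t_0}\to(0,\infty]$ is concave by Lemma \ref{lem:Minkowski}. If $u$ is infinite at one point, then it is infinite on all of $\U$ and the solution is stationary. Otherwise, as in \cite{Wa}, we let $t_0\to-\infty$: the concave functions $2\sqrt{-t_0}\,(\sqrt{u-t_0}-\sqrt{-t_0})$ converge to $u$.

For the second assertion, we make the minimum strict by subtracting $|\cdot-x|^4$ from $\Phi$. By Dini's theorem, a sequence of the functions $t_0+v_K$ converges to $u$ uniformly near $x$. Lemma \ref{lem:touch} then gives points $x_j\to x$ with $Q[\Phi](x_j)\ge1$, and $Q[\Phi]$ is upper semicontinuous.
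\end{proof}

\section{The asymptotic displacement}\label{sec:displacement}

Let $u$ be the arrival time of a slab solution and consider its Legendre transform
\[
\Psi(\xi,\zeta):=\sup_{(y,z)\in\U}\big(u(y,z)+y\cdot\xi+z\zeta\big)\,.
\]
For each $\xi$, the function $\Psi(\xi,\cdot)$ is either identically infinite, or convex and $\frac\pi2$-Lipschitz. For $s>0$, put $L_s(\zeta):=\int_0^\zeta s\arctan(\sigma/s)\,d\sigma$.

The first lemma says that there is no asymptotic Grim hyperplane narrower than $\Pi$. For curves, this was proved in \cite{BLTcsf} by estimating the enclosed area, and the asymptotic displacement was then used to identify the solution.

\begin{lemma}\label{lem:width}
If $\Psi(\xi,\cdot)$ is finite, then $|\xi|\le1$. If also $|\xi|=1$, then $\Psi(\xi,\zeta)=\Psi(\xi,0)+L_1(\zeta)$.
\end{lemma}
\begin{proof}
We may assume that $s:=|\xi|>0$. Write $\Psi(\zeta)$ for $\Psi(\xi,\zeta)$.

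\begin{claim}
The function $\Psi-L_s$ is convex.
\end{claim}
\begin{proof}[Proof of the claim]
If not, then $\Psi-\lambda L_s$ fails to be convex for some $\lambda\in(0,1)$. Adding an affine function to $\lambda L_s$, we obtain a function $M$ with $\Psi\le M$ near some point $\zeta_0$ and equality at $\zeta_0$. Put $z_0:=M'(\zeta_0)$. For $z$ near $z_0$, let $\zeta(z):=(M')^{-1}(z)$ and $\varphi(z):=M(\zeta(z))-z\zeta(z)$. Then
\begin{equation}\label{eq:varphi}
\varphi'(z_0)=-\zeta_0\,,\qquad-\varphi''(z_0)=\frac1{M''(\zeta_0)}=\frac{s^2+\zeta_0^2}{\lambda s^2}\,,
\end{equation}
and $u+y\cdot\xi\le\varphi(z)$ at all points of $\U$ with $z$ near $z_0$. Let $x_k=(y_k,z_k)$ be a maximizing sequence for $\Psi(\zeta_0)$. Any accumulation point of $z_k$ is a subgradient of $\Psi$ at $\zeta_0$, and so equals $z_0$. Thus $z_k\to z_0$ and $u(x_k)+y_k\cdot\xi-\varphi(z_k)\to0$.

Given a small $\delta>0$, consider the function
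\[
\Phi(x):=\varphi(z)-y\cdot\xi+\delta|x-x_k|^2\quad\text{on}\quad B:=\overline B_\delta(x_k)\,,
\]
where $k$ is so large that $|z_k-z_0|<\delta$ and $(u-\Phi)(x_k)>-\delta^3$. Fix $t_0<\min_B\Phi-\delta^3$. By \eqref{eq:sup}, there is $K\in\K$ with $x_k\in K\subset\Omega_{t_0}$ such that $t_0+v_K-\Phi>-\delta^3$ at $x_k$. On the other hand, $t_0+v_K-\Phi\le-\delta^3$ on both $K\cap\partial B$ and $B\cap\partial K$. So this function has an interior maximum in $K\cap B$, at which $Q[\Phi]\le1$ by Lemma \ref{lem:touch}. In particular, $-D^2\Phi(W,W)\le|W|^2$ there for all $W\in\ker D\Phi$.

As $\delta\to0$, the gradient of $\Phi$ at this point tends to $-(\xi,\zeta_0)\ne0$ and its Hessian tends to $\varphi''(z_0)\,dz^2$. Taking $W=(-\zeta_0\xi/s,s)$ in the limit gives $-s^2\varphi''(z_0)\le s^2+\zeta_0^2$, contrary to \eqref{eq:varphi}.
\end{proof}

Since $L_s(\zeta)/|\zeta|\to\pi s/2$, we have
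\[
\limsup_{|\zeta|\to\infty}\frac{\Psi(\zeta)-L_s(\zeta)}{|\zeta|}\le\frac\pi2(1-s)\,.
\]
For a convex function on $\R$, the left hand side is nonnegative, and it is zero only if the function is constant. The lemma follows.
\end{proof}

\begin{lemma}\label{lem:profile}
The solution sweeps out $\Pi$, and $u$ is $1$-Lipschitz in $y$. The limit \eqref{eq:g} exists and equals the lower semicontinuous function $\Psi(e,0)$. For all $e\in S^{n-1}$ and $|z|<\pi/2$,
\begin{equation}\label{eq:profile}
\sup_{y\in\R^n}\big(u(y,z)+y\cdot e\big)=\log\cos z+g(e)\,.
\end{equation}
\end{lemma}
\begin{proof}
If $-(\xi,\zeta)$ is a supergradient of $u$ at some point, then $\Psi(\xi,\zeta)<\infty$ and hence $|\xi|\le1$. Suppose that $\U$ lies in a halfspace $\{y\cdot\xi_0+z\zeta_0<c\}$. Then $\Psi(\xi+N\xi_0,\zeta+N\zeta_0)<\infty$ for all $N>0$, so $\xi_0=0$ by Lemma \ref{lem:width}. Thus $\U$ is a slab contained in $\Pi$, and so $\U=\Pi$.

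The bound on the supergradients gives the Lipschitz estimate. By that estimate, the expression in \eqref{eq:g} is nonincreasing in $t$. Its limit is therefore its supremum, which is $\Psi(e,0)$. This is a supremum of continuous functions of $e$.

The left hand side of \eqref{eq:profile} is a concave function of $z$. It is either identically infinite, in which case $g(e)=\infty$, or finite and bounded above, in which case $g(e)<\infty$. In the latter case, by Legendre duality and Lemma \ref{lem:width}, it equals
\[
\inf_\zeta\big(\Psi(e,\zeta)-z\zeta\big)=g(e)+\inf_\zeta\big(L_1(\zeta)-z\zeta\big)=g(e)+\log\cos z\,.\qedhere
\]
\end{proof}

The upper bound in \eqref{eq:formula} is immediate from \eqref{eq:profile}. We also obtain a lower bound at spatial infinity, away from the walls of the slab.

\begin{lemma}\label{lem:infinity}
If $|y_k|\to\infty$ and $z_k\to z\in(-\frac\pi2,\frac\pi2)$, then
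\[
\liminf_{k\to\infty}\big(u(y_k,z_k)+|y_k|\big)\ge\log\cos z+\inf g\,.
\]
\end{lemma}
\begin{proof}
Pass to a subsequence which realizes the lower limit, and assume that this is not $+\infty$. Let $-\xi_k$ be a supergradient of $u(\cdot,z_k)$ at $y_k$. Then $|\xi_k|\le1$ and, for every $y\in\R^n$,
\[
u(y_k,z_k)+|y_k|\ge u(y,z_k)+y\cdot\xi_k+(1-|\xi_k|)|y_k|\,.
\]
So $|\xi_k|\to1$, and we may assume that $\xi_k\to e\in S^{n-1}$. The lower limit is then at least $u(y,z)+y\cdot e$ for every $y$, and we conclude by \eqref{eq:profile}.
\end{proof}

We record a regularity statement, which is not needed later.

\begin{lemma}\label{lem:C11}
If $\Omega_t\ne\emptyset$, then $\partial\Omega_t$ is locally of class $C^{1,1}$.
\end{lemma}
\begin{proof}
We need this only under \eqref{eq:Dini}. In that case $g\not\equiv\infty$, as is shown in the next section, and so $\partial\Omega_t\subset\Pi$ by \eqref{eq:profile}. Let $x\in\partial\Omega_t$ and $t_0<t$. By \eqref{eq:sup}, $\sqrt{u-t_0}$ is a locally uniform limit of concave functions $\sqrt{v_K}$, and $x$ is not one of its maximum points. So $|Dv_K|\ge c>0$ near $x$ along the approximating sequence. The level sets of $v_K$ then have principal curvatures in $(0,c^{-1}]$ near $x$, and the bound passes to the limit.
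\end{proof}

\section{The inner barriers}\label{sec:barriers}

We now assume \eqref{eq:Dini}. Since $\omega$ is increasing, $\sum_{j\ge0}2^j\omega(2^{-j})<\infty$. We can therefore choose numbers $c_j>0$ such that
\[
\sum_{j\ge0}c_j=1\,,\qquad\sum_{j\ge0}2^jc_j<\infty\qquad\text{and}\qquad\frac{\omega(2^{-j})}{c_j}\to0\,.
\]
For $r\ge0$, put $\psi_j(r):=\sqrt{4^j+r^2}$ and
\[
\phi:=\sum_{j\ge0}c_j\psi_j\,,\qquad m:=1-(\phi')^2\,,\qquad\chi:=\phi-r\phi'=\sum_{j\ge0}\frac{4^jc_j}{\psi_j}\,.
\]
Then $0<m\le1$. By dominated convergence, $\chi(r)$ and $\phi(r)-r$ decrease to zero as $r\to\infty$. Each $\psi_j$ satisfies $\psi_j\ge1$ and
\[
0<\psi_j''\le2(1-\psi_j')\,,\qquad|\psi_j'''|\le3\psi_j''\,,\qquad\max\{1-\psi_j',\,r\psi_j''\}\le4^j/\psi_j\,.
\]
Summing, and using $m/2\le1-\phi'\le m$, we obtain
\begin{equation}\label{eq:phi}
\begin{gathered}
0<\phi''\le2m\,,\qquad|m'|\le4m\,,\qquad|m''|\le20m\,,\\
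m\le2\chi\,,\qquad0\le-rm'\le2\chi\,,\qquad0\le\frac{\phi'}r\le\frac1{\sqrt{1+r^2}}\,.
\end{gathered}
\end{equation}
Since $1-\psi_j'>1/4$ on $[0,2^j]$, we also have
\begin{equation}\label{eq:mlower}
m(r)\ge c_j/4\quad\text{for }r\le2^j\,.
\end{equation}

Define functions on $\Pi$ by
\begin{align*}
\ell_R(y,z)&:=\log\cos z-\sum_{j\ge0}c_j\sqrt{4^jR^2+|y|^2}&&(R\ge0)\,,\\
b_R(y,z)&:=\ell_R(y,z)-\tfrac1{12}m(|y|/R)\cos^2z&&(R\ge1)\,.
\end{align*}
Observe that $\ell_R(x)$ is jointly concave in $(x,R)$ and decreasing in $R$, with $\ell_0=\log\cos z-|y|$. Below, $\phi$, $m$ and $\chi$ are evaluated at $r=|y|/R$. Thus $\ell_R=\log\cos z-R\phi$ and $\partial_R\ell_R=-\chi$. By \eqref{eq:phi} and concavity in $R$,
\begin{equation}\label{eq:bell}
\ell_{R+1}\le b_R\le\ell_R\qquad\text{and}\qquad0\le-\partial_Rb_R\le2\chi\,.
\end{equation}

The smooth functions $b_R$ are strict inner barriers when $R$ is large.

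\begin{lemma}\label{lem:barrier}
There is $R_0\ge1$ such that $Q[b_R]\le1-m/8$ in $\Pi$ for all $R\ge R_0$.
\end{lemma}
\begin{proof}
Let $R\ge210$ and write $b=b_R$. Suppose first that $y\ne0$, and put $\hat y:=y/|y|$. Then $-Db=(q\hat y,\zeta)$, where
\[
q=\phi'\Big(1-\frac{\phi''\cos^2z}{6R}\Big)\qquad\text{and}\qquad\zeta=\tan z\,\Big(1-\frac m6\cos^2z\Big)\,.
\]
So $0\le q\le\phi'$, $1-q^2\ge m$ and $\tan^2z-\frac m3\sin^2z\le\zeta^2\le\tan^2z$. The horizontal vectors orthogonal to $y$ are eigenvectors of $-D^2b$, with eigenvalue
\[
\frac q{|y|}\le\mu:=\frac1{R\sqrt{1+r^2}}\,.
\]
The remaining eigenvalue of $-D^2b$ on $\ker Db$ is $\lambda:=-D^2b(W,W)$, where $W$ is the unit vector in the direction $(-\zeta\hat y,q)$. By \eqref{eq:phi},
\[
|D^2b(\hat y,\hat y)|\le\frac{4m}R\,,\qquad|D^2b(\hat y,\partial_z)|\le\frac m{3R}\,,\qquad-b_{zz}=1+\tan^2z-\frac m6\cos2z\,.
\]
Moreover,
\begin{align*}
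q^2+\zeta^2+q^2b_{zz}&=\zeta^2-q^2\tan^2z+\frac m6q^2(1-2\sin^2z)\\
&\ge(1-q^2)\tan^2z-\frac{2m}3\sin^2z+\frac m6q^2\ge\frac m6(q^2+\zeta^2)\,.
\end{align*}
Therefore
\[
\lambda\le\frac{-q^2b_{zz}}{q^2+\zeta^2}+\frac{5m}R\le1-\frac m6+\frac{5m}R\le1-\frac m7\,,
\]
and so, by homogeneity,
\begin{equation}\label{eq:Qb}
Q[b]\le f\Big(1-\frac m7,\mu,\dots,\mu\Big)\le1-\frac m7+\omega(2\mu)\,.
\end{equation}

When $y=0$, we have $m=1$ and $-D^2b$ is diagonal, with horizontal eigenvalues at most $\mu$. If $z\ne0$, then $\ker Db$ is horizontal. If $z=0$, then the vertical eigenvalue is $5/6<6/7$. So \eqref{eq:Qb} holds at these points too.

Finally, let $j\ge0$ be the least integer with $r\le2^j$. Then $2\mu\le\min\{2^{-j},2/R\}$, and \eqref{eq:mlower} gives
\[
\frac{\omega(2\mu)}m\le4\sup_{i\ge0}\frac{\min\{\omega(2^{-i}),\omega(2/R)\}}{c_i}\,.
\]
Since $\omega(2^{-i})/c_i\to0$ and $\omega(0)=0$, the right hand side tends to zero as $R\to\infty$. The lemma follows once it is below $1/56$.
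\end{proof}

Next we compare the barrier with an arbitrary slab solution. Lemma \ref{lem:infinity} gives no control near the walls, so we first move each half of the barrier towards the midplane.

\begin{lemma}\label{lem:lower}
If a slab solution has $g\ge0$, then $u\ge b_{R_0}$.
\end{lemma}
\begin{proof}
Write $b=b_{R_0}$ and recall that $b\le\log\cos z-|y|$. For small $\delta>0$, consider
\[
F_\delta(y,z):=u(y,z)-b(y,z+\delta)\quad\text{on}\quad\{0\le z<\tfrac\pi2-\delta\}\,.
\]
By Lemma \ref{lem:infinity}, $u+|y|$ is bounded below on this set, so $F_\delta\to\infty$ uniformly as $z\to\frac\pi2-\delta$. The same lemma then gives $\liminf_{|y|\to\infty}F_\delta\ge0$, uniformly in $z$. Hence $\inf F_\delta$ is attained if it is negative. By Lemmas \ref{lem:concave} and \ref{lem:barrier}, it cannot be attained where $z>0$. Thus $F_\delta\ge\min\{0,\inf_yF_\delta(y,0)\}$.

As $\delta\to0$, $b(\cdot,\delta)\to b(\cdot,0)$ uniformly. Arguing in the same way for $z\le0$, we conclude that
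\[
u-b\ge\min\Big\{0,\ \inf_y\,(u-b)(y,0)\Big\}\quad\text{in }\Pi\,.
\]
If the infimum on the right were negative, it would be attained, again by Lemma \ref{lem:infinity}. Then $u-b$ would have a minimum in $\Pi$, contrary to Lemmas \ref{lem:concave} and \ref{lem:barrier}.
\end{proof}

In particular, no slab solution has $g\equiv\infty$, since the lemma would then apply to $u-N$ for every $N$.

Now let $g\not\equiv\infty$ be any lower semicontinuous function from $S^{n-1}$ to $(-\infty,\infty]$. It is bounded below, so $g^*$ is finite, convex and $1$-Lipschitz. Define the envelopes
\[
w_R(y,z):=\sup_{y'\in\R^n}\big(\ell_R(y-y',z)-g^*(y')\big)\,,\qquad R\ge0\,.
\]
Then
\begin{equation}\label{eq:w}
w_0=\log\cos z-g^*(y)\qquad\text{and}\qquad w_0-R\phi(0)\le w_R\le w_0\,.
\end{equation}
The expression under the supremum is jointly concave in $(x,y',R)$. So $w_R(x)$ is jointly concave in $(x,R)$.

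\begin{lemma}\label{lem:sandwich}
A slab solution whose asymptotic displacement is at most $g$ satisfies $u\le w_0$. One whose asymptotic displacement is at least $g$ satisfies $u\ge w_{2R_0}$.
\end{lemma}
\begin{proof}
The first statement follows from \eqref{eq:profile}. For the second, fix $y'\in\R^n$. The slab solution with arrival time $u(y+y',z)+g^*(y')$ has asymptotic displacement at least $g(e)-y'\cdot e+g^*(y')\ge0$. By Lemma \ref{lem:lower} and \eqref{eq:bell}, this arrival time is at least $\ell_{2R_0}$.
\end{proof}

Together with \eqref{eq:w}, this proves \eqref{eq:formula}. The last property we need is that the flow halves the parameter of the envelope in finite time, at the cost of an arbitrarily small time shift.

\begin{lemma}\label{lem:relax}
For every $\eta>0$ there is $\tau>0$ such that
\[
\{w_{3R_0}>t+\tau+\eta\}\subset S_\tau\{w_{6R_0}>t\}\quad\text{for all }t\in\R\,.
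\]
\end{lemma}
\begin{proof}
Since $S_\tau$ preserves inclusions and commutes with translations, it suffices to prove this with $\ell$ in place of $w$. Since $\chi\to0$ at infinity and $m>0$, we can choose $c\in(0,1)$ such that $3c(10R_0\chi-\eta)\le m/16$ on $[0,\infty)$. Given $t_0\in\R$, define
\[
R(t):=R_0(1+5\mathrm e^{-ct})\qquad\text{and}\qquad\rho(x,t):=b_{R(t)}(x)-t_0-t-\eta(1-\mathrm e^{-ct})
\]
on $\Pi\times(-1,\infty)$. By \eqref{eq:bell} and Lemma \ref{lem:barrier},
\[
-\partial_t\rho\ge1-c\,\mathrm e^{-ct}(10R_0\chi-\eta)\ge1-\frac m{16}>Q[\rho(\cdot,t)]\,.
\]
The set $Z$ of Lemma \ref{lem:inner} is compact, because $\log\cos z-|y|-t\ge t_0$ on it. Let $\tau$ be the time at which $R(\tau)=2R_0$. By \eqref{eq:bell},
\[
Z_0\subset\{\ell_{6R_0}\ge t_0\}\qquad\text{and}\qquad Z_\tau\supset\{\ell_{3R_0}\ge t_0+\tau+\eta\}\,.
\]
For a given level $t$, we apply Lemma \ref{lem:inner} with $\Omega=\{\ell_{6R_0}>t\}$ and let $t_0\searrow t$.
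\end{proof}

\section{Existence and uniqueness}\label{sec:classification}

We continue to assume \eqref{eq:Dini}, and begin with uniqueness.

\begin{theorem}\label{thm:uniqueness}
If two slab solutions have asymptotic displacements $g\le\tilde g$, then their arrival times satisfy $u\le\tilde u$.
\end{theorem}
\begin{proof}
Let $w_R$ be the envelopes determined by $g$. By Lemma \ref{lem:sandwich}, $u\le w_0$ and $\tilde u\ge w_{6R_0}$. Fix $\eta>0$. For $\theta\in(0,1]$, consider the statement
\begin{equation}\label{eq:theta}
\tilde u\big((1-\theta)x+\theta x'\big)\ge(1-\theta)\big(u(x)-2\eta\big)+\theta w_{6R_0}(x')\quad\text{for all }x,x'\in\Pi\,.
\end{equation}
It is true when $\theta=1$.

\begin{claim}
If \eqref{eq:theta} holds for $\theta$, then it holds for $\theta/2$.
\end{claim}
\begin{proof}[Proof of the claim]
For all $t,t'\in\R$, \eqref{eq:theta} gives
\[
(1-\theta)\{u>t\}+\theta\{w_{6R_0}>t'\}\subset\{\tilde u>(1-\theta)(t-2\eta)+\theta t'\}\,.
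\]
Apply $S_\tau$ to both sides, with $\tau$ as in Lemma \ref{lem:relax}. By \eqref{eq:Minkowski},
\[
(1-\theta)\{u>t+\tau\}+\theta\{w_{3R_0}>t'+\tau+\eta\}\subset\{\tilde u>(1-\theta)(t-2\eta)+\theta t'+\tau\}\,.
\]
Given $x,x''\in\Pi$, let $t\nearrow u(x)-\tau$ and $t'\nearrow w_{3R_0}(x'')-\tau-\eta$. This yields
\begin{equation}\label{eq:step}
\tilde u\big((1-\theta)x+\theta x''\big)\ge(1-\theta)\big(u(x)-2\eta\big)+\theta\big(w_{3R_0}(x'')-\eta\big)\,.
\end{equation}
Now take $x''=\frac12(x+x')$. By the joint concavity of the envelopes,
\[
w_{3R_0}(x'')-\eta\ge\tfrac12w_0(x)+\tfrac12w_{6R_0}(x')-\eta\ge\tfrac12\big(u(x)-2\eta\big)+\tfrac12w_{6R_0}(x')\,.
\]
Inserting this in \eqref{eq:step} gives \eqref{eq:theta} with $\theta/2$ in place of $\theta$.
\end{proof}

So \eqref{eq:theta} holds for $\theta=2^{-k}$ and every $k$. Taking $x'=x$ and $k\to\infty$, we obtain $\tilde u\ge u-2\eta$. Since $\eta$ was arbitrary, $\tilde u\ge u$.
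\end{proof}

The same barriers give existence.

\begin{theorem}\label{thm:existence}
Every lower semicontinuous $g:S^{n-1}\to(-\infty,\infty]$ with $g\not\equiv\infty$ is the asymptotic displacement of a slab solution.
\end{theorem}
\begin{proof}
Let $E_t$ be the convex hull of the open set
\[
\bigcup_{y'\in\R^n}\big\{(y,z)\in\Pi:b_{R_0}(y-y',z)-g^*(y')>t\big\}\,.
\]
By Lemma \ref{lem:barrier}, we may apply Lemma \ref{lem:inner} to the spacetime translates of $b_{R_0}(x)-t$. Since $S_\tau E_t$ is convex, this gives $E_{t+\tau}\subset S_\tau E_t$. So the sets $S_\tau E_{t-\tau}$ increase with $\tau$. As $S_\sigma$ commutes with increasing unions,
\[
\Omega_t:=\bigcup_{\tau\ge0}S_\tau E_{t-\tau}
\]
is a convex ancient solution.

By \eqref{eq:bell}, $\{w_{2R_0}>t\}\subset E_t\subset\mathrm G^e_{t-g(e)}$ whenever $g(e)<\infty$. The Grim hyperplanes are smooth solutions, so Lemma \ref{lem:smooth} shows that the same inclusions hold for $\Omega_t$. That is, $w_{2R_0}\le u\le w_0$. In particular, $\{\Omega_t\}$ is a slab solution, and its asymptotic displacement $\hat g$ is at most $g$. Since $\phi(r)-r\to0$, the lower bound gives
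\[
\hat g(e)\ge\sup_y\big(w_{2R_0}(y,0)+y\cdot e\big)=\sup_{y'}\big(y'\cdot e-g^*(y')\big)\,.
\]
Taking $y'=Ne$, we find that
\[
\hat g(e)\ge\min_{e'\in S^{n-1}}\big(g(e')+N(1-e\cdot e')\big)\,.
\]
By lower semicontinuity, the right hand side tends to $g(e)$ as $N\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The norm $|A|_p$ is admissible, since $(\sum r_i^{-p})^{-1/p}$ is concave. It satisfies \eqref{eq:Dini} for $p>1$, since $\omega(s)\le(n-1)s^p/p$. For any admissible speed satisfying \eqref{eq:Dini}, Lemmas \ref{lem:profile} and \ref{lem:lower} show that $g$ is lower semicontinuous and not identically infinite. Theorems \ref{thm:uniqueness} and \ref{thm:existence} give the bijection and show that $g\le\tilde g$ implies $u\le\tilde u$. The converse is clear from \eqref{eq:g}. Finally, \eqref{eq:formula} follows from Lemma \ref{lem:sandwich} and \eqref{eq:w}, with $C=2R_0\phi(0)$.
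\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
For $P\in O(n)$, $a\in\R^n$ and $s\in\R$, the solution with arrival time $u(Py+a,\pm z)-s$ has asymptotic displacement $g(Pe)-a\cdot Pe-s$. So (a) follows from uniqueness. So does (d), because translation with velocity $(V,0)$ means that $u(y+sV,z)-s=u(y,z)$ for all $s$.

Since $g$ is bounded below, $g^*(Ny)/N\to\sup_{e\in D}y\cdot e$ locally uniformly as $N\to\infty$. Together with \eqref{eq:formula}, this gives (b). It also shows that the sublevel sets of $g^*$ are bounded exactly when $\sup_{e\in D}y\cdot e>0$ for all $y\ne0$, which is the first part of (c). Finally, if $e\cdot e_0\ge c>0$ on $D$, then $g^*(-Ne_0)\le-cN-\min g$, so $u$ is unbounded above.
\end{proof}

It remains to show that the Dini condition cannot be weakened.

\begin{theorem}\label{thm:sharp}
If $f$ is admissible and \eqref{eq:Dini} fails, then no slab solution has bounded asymptotic displacement.
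\end{theorem}
\begin{proof}
Suppose that one does. After a time translation, $g\le0$, and so $u\le\ell_0=\log\cos z-|y|$ by \eqref{eq:profile}. For $\sigma<1$, define $\beta$ by
\[
\beta(0)=0\,,\qquad\beta'(\sigma)=\frac1{1+\omega\big((1-\sigma)^{-1}\big)}\,.
\]
Since \eqref{eq:Dini} fails, $\beta(\sigma)-\sigma\to\infty$ as $\sigma\to-\infty$. Where $y\ne0$, the eigenvalues of $-D^2\ell_0$ on $\ker D\ell_0$ are $1,|y|^{-1},\dots,|y|^{-1}$. As $|y|<1-\ell_0$ and $\omega$ is strictly increasing,
\[
Q[\beta(\ell_0)]=\beta'(\ell_0)\big(1+\omega(|y|^{-1})\big)>1\,.
\]

Let $K\in\K$ lie in $\Omega_{t_0}$. By Lemma \ref{lem:touch}, $v_K-\beta(\ell_0)$ has no interior maximum where $y\ne0$. It has none where $y=0$ either, because $v_K$ is differentiable there while $-\beta(\ell_0)$ increases linearly in $|y|$. On $\partial K$, we have $v_K=0$ and $\ell_0>t_0$. Hence $v_K\le\beta(\ell_0)-\beta(t_0)\le-\beta(t_0)$ in $K$. By \eqref{eq:sup}, $u\le t_0-\beta(t_0)$ on $\Omega_{t_0}$. The right hand side tends to $-\infty$ as $t_0\to-\infty$, which is absurd.
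\end{proof}

\end{document}
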